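\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3.2cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\Nm}{\mathrm{N}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}

\theoremstyle{definition}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Lemma}[Th]{Lemma}
\newtheorem{Corollary}[Th]{Corollary}
\newtheorem{Proposition}[Th]{Proposition}
\newtheorem{Remark}[Th]{Remark}
\newtheorem{Definition}[Th]{Definition}
\newtheorem*{MainTh}{Theorem}

\begin{document}

\title{Finitely ramified pro-$2$ extensions of number fields are not large}
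\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Over every number field we find a nonzero abelian variety with only finitely many points in the maximal pro-$2$ extension unramified outside a prescribed finite set of primes. Consequently, no finitely ramified pro-$2$ extension of a number field is large (ample).
\end{abstract}

\maketitle

\section{Introduction}

Large fields were introduced by F.~Pop in his work on embedding problems \cite{Pop96}. A field is \emph{large}, or \emph{ample}, if every smooth curve over it with a rational point has infinitely many. Henselian fields, pseudo algebraically closed fields and the field of all totally real numbers are large, whereas number fields are not. It is usually difficult to prove that a given infinite extension of $\Q$ fails to be large, see the survey \cite{BF13}. One has to control the points of a single variety over infinitely many number fields at once.

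Such control is the subject of the Iwasawa theory of abelian varieties, which goes back to B.~Mazur \cite{Maz72}. By theorems of K.~Kato \cite{Kat04} and D.~Rohrlich \cite{Roh84}, an elliptic curve over $\Q$ has finite rank over any abelian extension of $\Q$ ramified at finitely many primes. Such fields are therefore not large, since A.~Fehm and S.~Petersen \cite{FP10} showed that nonzero abelian varieties have infinite rank over large fields of characteristic zero. Mazur and K.~Rubin \cite{MR18} obtained many further examples by building the field to suit a given variety. When the tower is given in advance and the base is an arbitrary number field, much less is known. For the cyclotomic $\Z_2$-extension, non-largeness would follow from Mazur's conjecture on the finite generation of Mordell--Weil groups, but we know of no unconditional proof in the literature. One cannot simply pass to a finite extension from the case of $\Q$, because a finite extension of a non-large field may be large \cite{Sri19}.

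In this article we settle the question at the prime $2$, for all base fields and all finitely ramified pro-$2$ towers. For a number field $k$ and a set $T$ of finite primes, write $k_T(2)$ for the maximal pro-$2$ extension of $k$ unramified at the finite primes outside $T$.

\begin{MainTh}
Let $k$ be a number field and $S_0$ a finite set of finite primes of $k$. There exist a set of primes $T\supseteq S_0$ of positive density and a nonzero abelian variety $B_{/k}$ such that $B(k_T(2))$ is finite. In particular, $k_{S_0}(2)$ is not large.
\end{MainTh}

This is Theorem \ref{main}. The Galois group of the tower need not be $2$-adic analytic. The result applies to $2$-class field towers, to the $2$-power division fields of any abelian variety, and to the iterated preimage fields of post-critically finite quadratic maps (see Corollary \ref{examples}). We make no claim about odd primes.

The abelian variety is built from a cubic extension $F/K$, where $K$ is a suitable finite extension of $k$. To $F$ and a set $\Sigma$ of primes above $2$ we attach a Selmer group $\Sel_\Sigma(F)$ with coefficients in $\F_2^2$. The proof answers two questions about these groups.
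\begin{enumerate}
\item For a fixed $F$, what does the vanishing of $\Sel_\Sigma(F)$ imply as one moves up the tower?
\item As $F$ varies, does $\Sel_\Sigma(F)$ ever vanish?
\end{enumerate}

For the first question, we show in Theorem \ref{criterion} that vanishing for a set $\Sigma$ containing exactly half of the primes above $2$ yields an abelian surface with trivial $2$-Selmer group in every layer. The passage from the base to the layers is the control argument of Mazur, in the exact form used by R.~Greenberg \cite[\S3]{Gre99}. Vanishing criteria of this type were combined with counting results, for the cyclotomic $\Z_p$-extension of $\Q$, by D.~Kundu and A.~Ray \cite{KR21}.

The second question is one of arithmetic statistics. Nonzero Selmer classes correspond to quartic extensions, as in the work of H.~Heilbronn \cite{Hei71} and M.~Bhargava \cite{Bha05} on class groups of cubic fields. Quartic extensions of any number field have been counted by Bhargava, A.~Shankar and X.~Wang \cite{BSW}. For the sets $\Sigma$ that we need, their theorem shows that the average size of $\Sel_\Sigma(F)$ is exactly $2$ (Theorem \ref{average}). This is not enough by itself, since every one of these groups could have order $2$. We exclude that possibility by considering all such $\Sigma$ together. It would force the global classes to form a maximum distance separable code indexed by the primes above $2$, and no such code exists once there are enough of these primes. This gives vanishing for a positive proportion of $F$ (Theorem \ref{positive}).

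\section{Background and Preliminaries}

\subsection{}\label{large}
We use two standard properties of large fields, see \cite[\S1]{Pop96} and \cite{BF13}. Over a large field, a smooth geometrically irreducible variety with a rational point has a Zariski dense set of rational points. Also, every algebraic extension of a large field is large. Thus, if a nonzero abelian variety has finitely many points over a field $L\subseteq\overline{\Q}$, then no subfield of $L$ is large.

\subsection{}
Identify $S_3$ with $\GL_2(\F_2)$, acting on the three nonzero vectors of $\F_2^2$. Identify $S_4$ with the affine group $\F_2^2\rtimes S_3$, acting on all four vectors. Let $k$ be a field of characteristic zero with absolute Galois group $G_k$. \'Etale $k$-algebras of degree $n$ correspond to conjugacy classes of continuous homomorphisms $G_k\to S_n$, and the automorphism group of an algebra is the centralizer of the image. The \emph{resolvent} of a quartic algebra is the cubic algebra obtained by composing with $S_4\to S_3$.

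Let $R$ be a cubic \'etale algebra, given by $\rho_R:G_k\to S_3$, and let $V_R$ be $\F_2^2$ with the action $\rho_R$. The determinant pairing identifies $V_R$ with its Cartier dual. A cocycle $c:G_k\to V_R$ defines a homomorphism $g\mapsto (c(g),\rho_R(g))$ to $S_4$, and hence a quartic algebra $Q_c$.

\begin{Lemma}\label{dictionary}
The following statements hold.
\begin{enumerate}
\item The map $c\mapsto Q_c$ induces a bijection between the $\Aut(R)$-orbits on $H^1(k,V_R)$ and the isomorphism classes of quartic \'etale algebras with resolvent $R$. If $Q$ corresponds to the orbit $O$, then
\[
\frac{1}{\#\Aut(Q)}=\frac{\#O}{\#H^0(k,V_R)\cdot\#\Aut(R)}.
\]
\item If $\rho_R$ is surjective, then the nonzero classes in $H^1(k,V_R)$ correspond bijectively to the isomorphism classes of quartic fields with Galois group $S_4$ and resolvent $R$.
\item Let $k$ be a non-archimedean local field of odd residue characteristic, with normalized valuation $v$. Then $v(\disc Q_c)\le 1$ if and only if $v(\disc R)\le 1$ and the class of $c$ is unramified. In that case $v(\disc Q_c)=v(\disc R)$.
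\end{enumerate}
\end{Lemma}

\begin{proof}
Cocycles are the same as lifts of $\rho_R$ to $S_4$. An element of $S_4$ which conjugates one lift to another lies in $V_R\rtimes\Aut(R)$. The subgroup $V_R$ changes a cocycle by coboundaries, with stabilizer $H^0(k,V_R)$. This gives the bijection in (1). It also shows that $\Aut(Q_c)$ is an extension of the stabilizer of $[c]$ in $\Aut(R)$ by $H^0(k,V_R)$, which gives the formula.

In (2) the group $\Aut(R)$ is trivial. Since $V_R$ is irreducible, the image of a lift is either $S_4$ or a complement to $V_R$. Every complement is the stabilizer of a point, and a lift has a fixed point exactly when $[c]=0$.

For (3), the discriminant of an \'etale algebra has valuation $0$ if and only if inertia acts trivially. It has valuation $1$ if and only if the image of inertia is generated by a transposition. In either case, for $Q_c$, inertia has a fixed point, which means that $[c]$ is unramified. If $[c]$ is unramified, then the action of inertia on the four points is the disjoint union of a fixed point and its action through $\rho_R$. The assertions follow.
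\end{proof}

\subsection{}\label{selmer}
We shall enlarge the base field so that it has many primes above $2$.

\begin{Definition}
A number field $K$ is \emph{admissible} if it is totally complex, its primes above $2$ all have the same local degree $e=[K_v:\Q_2]$, and their number is $2m$ for an integer $m\ge 4^e$.
\end{Definition}

\begin{Lemma}\label{admissible}
Every number field $k$ is contained in an admissible one.
\end{Lemma}

\begin{proof}
Let $K_1$ be a finite Galois extension of $\Q$ containing $k(\sqrt{-1})$, and let $e$ be its local degree at $2$. Choose distinct primes $\ell_1,\dots,\ell_{2e+1}\equiv 1\pmod 8$ unramified in $K_1$, and adjoin their square roots. Each $\ell_i$ is a square in $\Q_2$. So the local degree remains $e$, while the number of primes above $2$ is multiplied by $2\cdot 4^e$.
\end{proof}

From now on $K$ is admissible, $P$ is its set of primes above $2$, and $q:=4^e$. Thus $\#P=2m$ and $m\ge q$, and $K$ has $me$ archimedean places.

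Let $F/K$ be a non-Galois cubic extension in which every prime of $P$ is inert, and put $V=V_F$. Let $T_F\supseteq P$ be the set of all primes of $K$ inert in $F$. By a \emph{layer} we mean a finite Galois extension $L/K$ contained in $K_{T_F}(2)$. For a layer $L$ and a subset $\Sigma\subseteq P$, define
\[
\Sel_\Sigma(F,L):=\left\{c\in H^1(L,V)\ \middle|\ \begin{array}{l} c \text{ is unramified at every finite prime } w\nmid 2,\\ c \text{ is trivial at every prime } w \text{ above } P\setminus\Sigma\end{array}\right\}.
\]
These groups are finite. We write $\Sel_\Sigma(F):=\Sel_\Sigma(F,K)$.

\begin{Lemma}\label{local}
Let $w$ be a prime of a layer $L$ lying above $v\in T_F$. Then $H^0(L_w,V)=0$. If $v\notin P$, then $H^1(L_w,V)=0$. If $v\in P$, then $\#H^1(K_v,V)=q$.
\end{Lemma}

\begin{proof}
The group $G_{K_v}$ acts on $V$ through a group of order $3$, which fixes no nonzero vector. Since $[L_w:K_v]$ is a power of $2$, the group $G_{L_w}$ has the same image. Hence $H^0(L_w,V)=0$, and $H^2(L_w,V)=0$ by local duality. Now apply the local Euler characteristic formula.
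\end{proof}

\begin{Lemma}\label{duality}
For every $\Sigma\subseteq P$,
\[
\#\Sel_\Sigma(F)=q^{\#\Sigma-m}\cdot\#\Sel_{P\setminus\Sigma}(F).
\]
\end{Lemma}

\begin{proof}
Let $\mathcal{L}_v\subseteq H^1(K_v,V)$ be the local conditions defining $\Sel_\Sigma(F)$. At a finite prime $v\nmid 2$, the unramified subgroup is its own annihilator under the Tate pairing and has order $\#H^0(K_v,V)$. Hence the dual Selmer group is $\Sel_{P\setminus\Sigma}(F)$. Since $H^0(K,V)=0$, the Greenberg--Wiles formula \cite[\S2.3]{DDT} reads
\[
\frac{\#\Sel_\Sigma(F)}{\#\Sel_{P\setminus\Sigma}(F)}=\prod_v\frac{\#\mathcal{L}_v}{\#H^0(K_v,V)}.
\]
The factor is $q$ for $v\in\Sigma$, it is $1/4$ at each of the $me$ archimedean places, and it is $1$ elsewhere.
\end{proof}

\subsection{}
Finally, we recall the counting theorem. Let $\cS_v$ be a set of isomorphism classes of \'etale $K_v$-algebras of degree $n$. Its \emph{mass} is
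\[
\mathfrak{m}_v(\cS_v):=\left(1-\frac{1}{\Nm v}\right)\sum_{R\in\cS_v}\frac{1}{\Nm(\disc R)\cdot\#\Aut(R)}
\]
if $v$ is finite, and $\mathfrak{m}_v(\cS_v):=\sum_{R\in\cS_v}1/\#\Aut(R)$ if $v$ is archimedean.

\begin{Th}[Bhargava--Shankar--Wang]\label{bsw}
Let $n\in\{3,4\}$. For each place $v$ of $K$, let $\cS_v$ be a nonempty set of isomorphism classes of \'etale $K_v$-algebras of degree $n$. Assume that for all but finitely many $v$, the set $\cS_v$ contains every algebra whose discriminant has valuation at most $1$. Consider the isomorphism classes of degree $n$ extensions $M/K$ with Galois group $S_n$ such that $M\otimes_K K_v\in\cS_v$ for all $v$. As $X\to\infty$, the number of these with $\Nm(\disc M/K)\le X$ is asymptotic to
\[
\frac12\Res_{s=1}\zeta_K(s)\cdot\prod_v\mathfrak{m}_v(\cS_v)\cdot X.
\]
\end{Th}

\begin{proof}
This is \cite[Theorem 2]{BSW}. The count of cubic extensions of a number field goes back to B.~Datskovsky and D.~Wright \cite{DW88}.
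\end{proof}

\section{Results for a fixed cubic extension and varying layer}

Throughout this section, $F/K$ is a fixed cubic extension as in \S\ref{selmer}. We first show that the vanishing of a Selmer group persists in the tower.

\begin{Lemma}\label{control}
If $\Sel_\Sigma(F)=0$, then $\Sel_\Sigma(F,L)=0$ for every layer $L$.
\end{Lemma}

\begin{proof}
The $2$-group $G=\Gal(L/K)$ acts on the $\F_2$-vector space $\Sel_\Sigma(F,L)$, so it suffices to show that every invariant class is zero. Lemma \ref{local} gives $H^0(L,V)=0$. By inflation--restriction, an invariant class is the restriction of some $c\in H^1(K,V)$.

We check that $c\in\Sel_\Sigma(F)$. A finite prime $v\notin T_F$ is unramified in $L$, so $c$ is unramified at $v$. For $v\in T_F\setminus P$ we have $H^1(K_v,V)=0$. For $v\in P\setminus\Sigma$ and $w\mid v$, the map $H^1(K_v,V)\to H^1(L_w,V)$ is injective because $H^0(L_w,V)=0$. Hence $c$ is trivial at $v$. It follows that $c=0$.
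\end{proof}

Next we realize these local conditions on an abelian variety. The set $\Sigma$ is recorded by the position of $\mu_2$ inside the $2$-torsion of an elliptic curve.

\begin{Lemma}\label{curve}
For every $\Sigma\subseteq P$ there is an elliptic curve $E_\Sigma$ over $K$, with a $K$-rational basis $t_1,t_2$ of $E_\Sigma[2]$, such that
\begin{enumerate}
\item $E_\Sigma$ has split multiplicative reduction at every $v\in P$,
\item the image of $-1$ under the Tate uniformization at $v$ is $t_1$ if $v\in\Sigma$, and is $t_2$ if $v\in P\setminus\Sigma$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $v\in P$, and consider a Tate curve over $K_v$ whose parameter is a square $u^2$. Its points of order $2$ are the images of $-1$, $u$ and $-u$, and all are rational. The first is the only one with nonsingular reduction. Choose a basis $t_1,t_2$ of the $2$-torsion satisfying (2), and write the curve as
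\[
y^2=x(x-a_v)(x-b_v),\qquad t_1=(0,0),\quad t_2=(a_v,0).
\]
Fix a change of variables taking this equation to a minimal one. Suppose that $(a,b)$ is close enough to $(a_v,b_v)$. Then the same change of variables takes $y^2=x(x-a)(x-b)$ to an integral equation with the same reduction, and corresponding points of order $2$ have the same reductions. So (1) and (2) hold at $v$ for the new curve. By weak approximation, we may choose $(a,b)\in K^2$ close to $(a_v,b_v)$ for all $v\in P$.
\end{proof}

We fix such a curve $E_\Sigma$ for each $\Sigma\subseteq P$. This choice depends only on $K$, and not on $F$. With $E=E_\Sigma$, put
\[
A=A_{\Sigma,F}:=\ker\left(\Tr:\Res_{F/K}E\longrightarrow E\right).
\]
This is an instance of the twisting construction in \cite{MRS07}. A geometric point of $A$ is a triple of points of $E$ with sum zero, indexed by the three $K$-embeddings of $F$. Thus $A$ is an abelian surface which becomes $E^2$ over the Galois closure $\widetilde F$ of $F/K$. The sum-zero subspace of the permutation module $\F_2^3$ is $V$. Therefore
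\begin{equation}\label{split}
A[2]=V\otimes E[2]=(V\otimes t_1)\oplus(V\otimes t_2).
\end{equation}

\begin{Proposition}\label{descent}
Assume that every prime of bad reduction of $E_\Sigma$ lies in $T_F$. For every layer $L$, the decomposition \eqref{split} identifies the $2$-Selmer group $\Sel_2(A/L)$ with a subgroup of
\[
\Sel_\Sigma(F,L)\oplus\Sel_{P\setminus\Sigma}(F,L).
\]
\end{Proposition}

\begin{proof}
Let $w$ be a finite prime of $L$ above $v$. Let $(c_1,c_2)\in H^1(L_w,V)^2$ be the Kummer class of a point of $A(L_w)$. If $v\in T_F\setminus P$, both components vanish by Lemma \ref{local}.

Suppose that $v\notin T_F$, and let $M$ be the maximal unramified extension of $L_w$. The algebra $F\otimes_K M$ is a product of strictly henselian fields of odd residue characteristic, over which $E$ has good reduction. Hence $E(F\otimes_K M)$ is $2$-divisible. Given $x\in A(M)$, write $x=2y$ with $y\in E(F\otimes_K M)$. Then $\Tr y\in E[2]$. The point $y'=y+\Tr y$ satisfies $2y'=x$ and $\Tr y'=4\Tr y=0$. So $A(M)$ is $2$-divisible, and $c_1$ and $c_2$ are unramified.

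Suppose that $v\in\Sigma$, and let $L'=F\otimes_K L_w$, the unramified cubic extension of $L_w$. Over $L'$ the surface $A$ is the square of the Tate curve $E$. A point of $E(L')$ is the image of some $z\in (L')^{\times}$. Its Kummer class is represented by $g\mapsto g(\sqrt z)/\sqrt z$, which takes values in $\langle t_1\rangle$. Thus $c_2$ restricts to zero over $L'$. Since $[L':L_w]$ is odd, $c_2=0$. In the same way, $c_1=0$ if $v\in P\setminus\Sigma$.
\end{proof}

\begin{Th}\label{criterion}
Let $\Sigma\subseteq P$ have $m$ elements. Assume that
\begin{enumerate}
\item every prime of bad reduction of $E_\Sigma$ is inert in $F$,
\item $\Sel_\Sigma(F)=0$.
\end{enumerate}
Then $\Sel_2(A_{\Sigma,F}/L)=0$ for every layer $L$, and the group $A_{\Sigma,F}(K_{T_F}(2))$ is finite.
\end{Th}

\begin{proof}
Since $\#\Sigma=m$, Lemma \ref{duality} gives $\Sel_{P\setminus\Sigma}(F)=0$. The first assertion now follows from Lemma \ref{control} and Proposition \ref{descent}. In particular $A(L)/2A(L)=0$, so $A(L)$ is finite of odd order by the Mordell--Weil theorem. Hence every point of $A(K_{T_F}(2))$ has finite odd order.

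Put $N=\widetilde F\cdot K_{T_F}(2)$, a pro-$2$ extension of $\widetilde F$. It remains to show that $E(N)$ has finitely many points of odd order. The curve $E$ has no complex multiplication, since its $j$-invariant is not integral. By Serre's theorem \cite{Ser72}, the image $U$ of $G_{\widetilde F}$ in $\prod_\ell\GL_2(\Z_\ell)$ is open. The image $U'$ of $G_N$ is normal in $U$ with pro-$2$ quotient, so it contains every pro-$\ell$ subgroup of $U$ for odd $\ell$. Therefore $U'$ contains an open subgroup of the factor $\GL_2(\Z_\ell)$ for every odd $\ell$. For almost all $\ell$ it contains $\SL_2(\Z_\ell)$, which is generated by its unipotent subgroups. Thus $E(N)[\ell^\infty]$ is finite for every odd $\ell$, and zero for almost all $\ell$.
\end{proof}

\section{Results for a fixed set of primes and varying cubic extension}

In this section, $S$ is a fixed finite set of finite primes of $K$ containing $P$. Let $\cF$ be the set of isomorphism classes of non-Galois cubic extensions $F/K$ such that
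\begin{enumerate}
\item every prime of $S$ is inert in $F$,
\item the relative discriminant of $F/K$ is squarefree.
\end{enumerate}
For a subset $\mathcal{G}\subseteq\cF$, write $\mathcal{G}(X)$ for the set of $F\in\mathcal{G}$ with $\Nm(\disc F/K)\le X$. We need two facts about the groups $\Sel_\Sigma(F)$. The first holds on average and the second holds for each $F$.

\begin{Th}\label{average}
For every $\Sigma\subseteq P$,
\[
\lim_{X\to\infty}\frac{1}{\#\cF(X)}\sum_{F\in\cF(X)}\#\Sel_\Sigma(F)=1+q^{\#\Sigma-m}.
\]
\end{Th}

\begin{Proposition}\label{support}
For every $F\in\cF$ there is a subset $\Sigma\subseteq P$ with $m$ elements such that $\Sel_\Sigma(F)$ strictly contains $\Sel_\emptyset(F)$.
\end{Proposition}

The proofs are given in \S\ref{proofaverage} and \S\ref{proofsupport}. We first deduce the main results.

\begin{Th}\label{positive}
Let $\cZ$ be the set of $F\in\cF$ such that $\Sel_\Sigma(F)=0$ for at least one $\Sigma\subseteq P$ with $m$ elements. Then
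\[
\liminf_{X\to\infty}\frac{\#\cZ(X)}{\#\cF(X)}\ \ge\ 2q^{-m}\binom{2m}{m}^{-1}>0.
\]
\end{Th}

\begin{proof}
Put $b=\binom{2m}{m}$ and $s(F)=\sum_{\#\Sigma=m}\#\Sel_\Sigma(F)$. We claim that for every $F\in\cF$,
\begin{equation}\label{key}
s(F)\ \ge\ 2b+2\left(\#\Sel_\emptyset(F)-1\right)-b\cdot\mathbf{1}_{\cZ}(F).
\end{equation}
If $F\in\cZ$, then $\Sel_\emptyset(F)=0$, and \eqref{key} is the trivial bound $s(F)\ge b$. If $F\notin\cZ$, then each of the $b$ terms of $s(F)$ is at least $2$. By Proposition \ref{support}, one of them is at least $2\cdot\#\Sel_\emptyset(F)$. This proves the claim.

By Theorem \ref{average}, the average of $s(F)$ over $\cF(X)$ tends to $2b$, and the average of $\#\Sel_\emptyset(F)-1$ tends to $q^{-m}$. Averaging \eqref{key} gives the result.
\end{proof}

\begin{Th}\label{main}
Let $k$ be a number field and $S_0$ a finite set of finite primes of $k$. There exist a set of primes $T\supseteq S_0$ of positive density and a nonzero abelian variety $B_{/k}$ such that $B(k_T(2))$ is finite. In particular, no subfield of $k_T(2)$ is large.
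\end{Th}

\begin{proof}
By Lemma \ref{admissible}, choose an admissible field $K\supseteq k$. After enlarging $S_0$, we may assume that it contains a prime $\mathfrak{q}$ unramified in $K$. Let $S$ consist of $P$, the primes above $S_0$, and the primes of bad reduction of the finitely many curves $E_\Sigma$. Theorem \ref{positive} provides $F\in\cF$ and $\Sigma\subseteq P$ with $\#\Sigma=m$ and $\Sel_\Sigma(F)=0$. Since $S\subseteq T_F$, Theorem \ref{criterion} shows that $A=A_{\Sigma,F}$ has finitely many points over $K_{T_F}(2)$.

Let $T$ be the set of primes of $k$ above which every prime of $K$ lies in $T_F$. It contains $S_0$. For a prime unramified in $F$, membership in $T$ depends only on its Frobenius class in the Galois closure of $F/k$. The prime $\mathfrak{q}$ is unramified in $F$ and lies in $T$. So $T$ has positive density by Chebotarev's theorem.

Put $B=\Res_{K/k}A$. As $k_T(2)/k$ is Galois, the $K$-algebra $K\otimes_k k_T(2)$ is a finite product of copies of the compositum $K\cdot k_T(2)$. This compositum is contained in $K_{T_F}(2)$. Hence $B(k_T(2))=A(K\otimes_k k_T(2))$ is finite. The last assertion follows from \S\ref{large}.
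\end{proof}

\begin{Corollary}\label{examples}
Let $L$ be a Galois extension of a number field $k$, ramified at finitely many primes, such that $\Gal(L/k)$ has an open pro-$2$ subgroup. Then neither $L$ nor any finite extension of $L$ is large. This applies to each of the following fields.
\begin{enumerate}
\item The compositum of all $\Z_2$-extensions of $k$.
\item The Hilbert $2$-class field tower of $k$.
\item The field $k(J[2^\infty])$, for any abelian variety $J_{/k}$.
\item The field generated over $k$ by all iterated preimages of $a$ under $f$, where $f\in k(x)$ is post-critically finite of degree $2$ and $a\in\mathbb{P}^1(k)$ is not post-critical.
\end{enumerate}
\end{Corollary}

\begin{proof}
A finite extension of $L$ is contained in $k'_{S_0}(2)$ for some number field $k'$ and some finite set $S_0$, so Theorem \ref{main} applies. The hypotheses are standard for the fields in (1), (2) and (3). In (4), the Galois group acts faithfully on a binary rooted tree, so it is pro-$2$. Only finitely many primes ramify, by \cite{BIJ17}.
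\end{proof}

\subsection{Average results on Selmer groups}\label{proofaverage}
We compare the number of cubic extensions in $\cF(X)$ with the number of quartic extensions attached to their Selmer classes.

\begin{proof}[Proof of Theorem \ref{average}]
The family $\cF$ is cut out by the following sets $\mathcal{C}_v$ of cubic algebras. For archimedean $v$, the set $\mathcal{C}_v$ consists of $\mathbb{C}^3$. For $v\in S$, it consists of the unramified cubic field extension $R_v$ of $K_v$. For finite $v\notin S$, it consists of all algebras whose discriminant has valuation at most $1$, and its mass is $1-(\Nm v)^{-2}$. By Theorem \ref{bsw}, $\#\cF(X)$ is asymptotic to a positive multiple of $X$.

For each $v\in P$, fix an $\Aut(R_v)$-orbit $O_v\subseteq H^1(K_v,V_{R_v})$, and let $Q_v$ be the corresponding quartic algebra. Put $D=\prod_{v\in P}\Nm(\disc Q_v)$. Let $n_O(X)$ be the number of pairs $(F,c)$, where $F\in\cF(X)$ and $c\in\Sel_P(F)$ is a nonzero class whose localization lies in $O_v$ for every $v\in P$.

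Define sets $\mathcal{Q}_v$ of quartic algebras by
\[
\mathcal{Q}_v=
\begin{cases}
\{\mathbb{C}^4\} & \text{if } v \text{ is archimedean},\\
\{Q_v\} & \text{if } v\in P,\\
\{K_v\times R_v\} & \text{if } v\in S\setminus P,\\
\{Q : v(\disc Q)\le 1\} & \text{otherwise}.
\end{cases}
\]
By Lemmas \ref{dictionary} and \ref{local}, the pairs $(F,c)$ correspond bijectively to the $S_4$-quartic extensions $Q/K$ with $Q\otimes_K K_v\in\mathcal{Q}_v$ for all $v$. The discriminants of $Q$ and $F$ agree away from $2$, and $F$ is unramified above $2$. Hence
\[
\Nm(\disc Q/K)=D\cdot\Nm(\disc F/K).
\]
Applying Theorem \ref{bsw} with $n=4$ and bound $DX$, and with $n=3$ and bound $X$, we find that
\[
\lim_{X\to\infty}\frac{n_O(X)}{\#\cF(X)}=D\prod_v\frac{\mathfrak{m}_v(\mathcal{Q}_v)}{\mathfrak{m}_v(\mathcal{C}_v)}.
\]

At an archimedean place the ratio of masses is $3!/4!=1/4$. At a finite prime $v\nmid 2$, the members of $\mathcal{Q}_v$ with a given resolvent $R\in\mathcal{C}_v$ correspond to the orbits of unramified classes, and they have the same discriminant ideal as $R$. There are $\#H^0(K_v,V_R)$ unramified classes, so Lemma \ref{dictionary}(1) shows that the ratio is $1$. At $v\in P$ we have $H^0(K_v,V_{R_v})=0$, and the same lemma gives the ratio $\#O_v/\Nm(\disc Q_v)$. Therefore
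\[
\lim_{X\to\infty}\frac{n_O(X)}{\#\cF(X)}=4^{-me}\prod_{v\in P}\#O_v=q^{-m}\prod_{v\in P}\#O_v.
\]
Now sum over all choices of orbits with $O_v=\{0\}$ for $v\notin\Sigma$. Since $\#H^1(K_v,V_{R_v})=q$, the average number of nonzero classes in $\Sel_\Sigma(F)$ is $q^{\#\Sigma-m}$.
\end{proof}

\begin{Remark}
The exact value of the constant in Theorem \ref{average} is essential for \eqref{key}, and it can be checked by duality. Suppose the averages were $1+\kappa q^{\#\Sigma-m}$ with $\kappa$ independent of $\Sigma$. Lemma \ref{duality} with $\Sigma=P$ would give $1+\kappa q^m=q^m(1+\kappa q^{-m})$, which forces $\kappa=1$.
\end{Remark}

\subsection{Classes supported on half of the primes above $2$}\label{proofsupport}
The argument below is the classical bound on the length of a maximum distance separable code (compare \cite[Chapter 11]{MS77}), applied to an additive code. It is the only place where the inequality $m\ge q$ is used.

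\begin{proof}[Proof of Proposition \ref{support}]
Let $H$ be the image of the localization map
\[
\Sel_P(F)\longrightarrow\bigoplus_{v\in P}H^1(K_v,V).
\]
Its kernel is $\Sel_\emptyset(F)$, so $\#H=q^m$ by Lemma \ref{duality}. Each of the $2m$ summands has order $q$. We must show that some nonzero element of $H$ has at most $m$ nonzero coordinates. Suppose not.

Choose $I\subseteq P$ with $m+2$ elements, and let $H_I\subseteq H$ be the subgroup of elements vanishing outside $I$. Its order $h$ satisfies $h\ge q^m/q^{m-2}=q^2$. For each $v\in I$, at least $h/q-1$ nonzero elements of $H_I$ vanish at $v$. By assumption, no nonzero element of $H_I$ vanishes at two primes of $I$. Hence
\[
(m+2)\left(\frac hq-1\right)\le h-1.
\]
On the other hand, $h\ge q^2$ gives $h-1\le(q+1)(h/q-1)$. Therefore $m+2\le q+1$, which contradicts $m\ge q$.
\end{proof}

\end{document}
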